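\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amssymb,mathtools,enumitem,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hr}{\hat\rho}
\newcommand{\bw}{\bar w}
\setlist[enumerate]{label=(\alph*)}

\title{Fractional colouring of triangle-free graphs beyond Shearer's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every triangle-free graph of maximum degree~$\Delta$ has fractional chromatic number at most
$\Delta/(\ln\Delta+(1-o(1))\ln\ln\Delta)$. The best previous denominator was $\ln\Delta-1+o(1)$. It follows that
$R(3,t)\le t^2/(\ln t+(1-o(1))\ln\ln t)$. The proof starts from the hard-core distribution and enlarges the random
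independent set by exchanges that remove $k$ vertices and insert $k+1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A question from Ramsey theory}
The Ramsey number $R(3,t)$ is the least $n$ such that every triangle-free graph on $n$ vertices has an independent set of size~$t$. Its best upper bounds come from the decreasing function
\[ f(y)\coloneqq\frac{y\ln y-y+1}{(y-1)^2},\qquad f(0)=1,\quad f(1)=\tfrac12 .\]

\begin{thm}[Shearer~\cite{She83}]
A triangle-free graph with $n$ vertices and average degree $d$ has an independent set of size at least $f(d)n$.
\end{thm}

Here $df(d)=\ln d-1+o(1)$, and Shearer's later refinement~\cite{She91} also gives $\ln d+O(1)$. Hence $R(3,t)\le t^2/(\ln t-O(1))$. Hefty, Horn, King and Pfender~\cite{HHKP} proved that $R(3,t)\ge(\frac12+o(1))t^2/\ln t$.

\subsection{Previous results on the fractional chromatic number}
The \emph{fractional chromatic number} $\chi_f(G)$ is the least $r$ for which some random independent set of $G$ contains each vertex with probability at least $1/r$. Thus $\alpha(G)\ge|V(G)|/\chi_f(G)$.

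Let $G$ be triangle-free with maximum degree $\Delta$. Molloy~\cite{Mol19} proved that $\chi(G)\le(1+o(1))\Delta/\ln\Delta$. The random regular graphs of Bollob\'as~\cite{Bol81} show that this is within a factor $2$ of the truth, even for $\chi_f$. Pirot and Sereni obtained an explicit bound from the hard-core model.

\begin{thm}[Pirot and Sereni~\cite{PS21}]\label{thm:PS}
Every triangle-free graph $G$ of maximum degree $\Delta$ satisfies
\[\chi_f(G)\le1+\min_{k\in\mathbb N}\inf_{\lambda>0}\frac{(1+\lambda)^k+\lambda(1+\lambda)\Delta}{\lambda(1+k\lambda)}.\]
\end{thm}

They deduce that $\chi_f(G)\le\Delta/(\ln\Delta-2\ln\ln\Delta-O(1))$. For large $\Delta$, the best bound we know of is $\chi_f(G)\le1/f(\Delta)$. It is the case $w\equiv1$ of the next theorem, which Davies~\cite{Dav26} has recently extended to locally sparse graphs.

\begin{thm}[Martinsson and Steiner~\cite{MS25}]\label{thm:MS}
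For every triangle-free graph with positive vertex weights $w$, some random independent set contains each vertex $v$ with probability at least $f\big(w(N(v))/w(v)\big)$.
\end{thm}

\subsection{Our results}

\begin{thm}\label{thm:main}
Every triangle-free graph $G$ of maximum degree at most $\Delta$ satisfies
\[\chi_f(G)\le\frac{\Delta}{\ln\Delta+(1-o(1))\ln\ln\Delta}\qquad(\Delta\to\infty).\]
\end{thm}

The resulting bound on the independence number also exceeds Shearer's. A triangle-free graph with no independent set of size $t$ has maximum degree less than $t$, so we obtain the following.

\begin{cor}
$R(3,t)\le t^2/(\ln t+(1-o(1))\ln\ln t)$.
\end{cor}

We do not improve the leading constant. The second-order term matches that of the reconstruction threshold of the hard-core model on the $\Delta$-regular tree; see Section~\ref{sec:conclusion}.

Here is the plan. We draw an independent set $\bI$ from the hard-core model at a small fugacity. Inserting uncovered vertices until none remains would recover Shearer's bound. We continue with \emph{spiders}, which remove $k$ vertices and insert $k+1$. Vertices with one neighbour in $\bI$ outnumber uncovered vertices by a factor of about $\ln\Delta$, and this pays for the term $\ln\ln\Delta$. The obstacle is that two vertices may share many of their relevant neighbours. Section~\ref{sec:structure} shows that such pairs either can be avoided, or directly give a much larger independent set. Section~\ref{sec:process} analyses the exchanges.

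The local analysis of the hard-core model comes from~\cite{DJPR18,DJKP20,PS21}. The exchanges are a form of local search, as in~\cite{KMSV}. We perform them by a nibble with equalising coin flips, in the tradition of~\cite{AKS81,Kim95}; see~\cite{CJMS} for a nibble under a codegree condition. The proof of Lemma~\ref{lem:tests} uses the idea of the deletion method~\cite{JR04}.

\subsection{Notations}
For a function $c$ on the vertices, $c(S)=\sum_{v\in S}c_v$, and $\alpha_c(G)$ is the maximum of $c$ over independent sets. A vertex $v$ is \emph{free} for an independent set $J$ if $N[v]\cap J=\varnothing$. The hard-core distribution at fugacity $\lambda$ gives $J$ a probability proportional to $\lambda^{|J|}$.

Fix $\eps\in(0,1/100)$ and $k=\lceil2/\eps\rceil$. Then choose $\delta$, $1/C$, $\gamma$, $\eta$ in this order, each small enough in terms of the preceding constants. Asymptotics are for $\Delta\to\infty$. Implied constants may depend on all these constants, except that those in $O_k(\cdot)$ depend only on $k$. We omit harmless roundings, and set
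\begin{gather*}
x=\ln\Delta,\qquad L=\ln x,\qquad z=L^{100},\qquad s=x^{\eps/4},\qquad \tau=x^{-\eps},\\
D=x^C,\qquad (1+\lambda)^D=\Delta,\qquad g=(C+1-7\eps)L .
\end{gather*}
Note that $x\le\lambda D\le x+o(1)$.

\section{Technical lemmas}

\subsection{Boosting the hard-core distribution}
We use the greedy fractional colouring lemma in the following form.

\begin{lemma}[Davies, de Joannis de Verclos, Kang and Pirot~\cite{DJKP20}]\label{lem:greedy}
Let $G$ have maximum degree at most $\Delta$, and let $M,X>0$. Suppose that every induced subgraph $H$ has a random independent set $\mathbf J$ with $M\,\Pp[v\in\mathbf J]+\E|N(v)\cap\mathbf J|\ge X$ for all $v\in V(H)$. Then $\chi_f(G)\le(M+\Delta)/X$.
\end{lemma}

The paper is devoted to the next statement.

\begin{prop}\label{prop:boost}
Let $\Delta$ be large, let $G=(V,E)$ be triangle-free with maximum degree at most $\Delta$, and let $\bI$ follow the hard-core distribution at fugacity $\lambda$. If $c\colon V\to\mathbb R_{>0}$ satisfies $\E c(\bI)\ge c(V)/\Delta$, then $\alpha_c(G)\ge(1+\frac g{\lambda D})\E c(\bI)$.
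\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The proposition gives $\alpha_c(G)\ge(1+\frac g{\lambda D})(\E c(\bI)-c(V)/\Delta)$ for all $c>0$, hence for all $c\ge0$. By linear programming duality, some random independent set $\mathbf J$ has $\Pp[v\in\mathbf J]\ge(1+\frac g{\lambda D})(\Pp[v\in\bI]-1/\Delta)$ for every $v$.

Let $M=\Delta/x$. Condition on $\bI\setminus N[v]$, and suppose that $y$ neighbours of $v$ are free for this set. They are pairwise non-adjacent. So, with $t=y\ln(1+\lambda)$, the conditional value of $M\,\Pp[v\in\bI]+\E|N(v)\cap\bI|$ is
\[\frac{M\lambda+y\lambda(1+\lambda)^{y-1}}{\lambda+(1+\lambda)^y}\ge\frac{M\lambda e^{-t}+t}{(1+\lambda)^2}\ge\frac{1+\ln(M\lambda)}{(1+\lambda)^2}\ge x-CL.\]
The corresponding quantity for $\mathbf J$ is at least $(1+\frac g{\lambda D})(x-CL-2)\ge x+(1-7\eps)L-3$. This applies to every induced subgraph. Lemma~\ref{lem:greedy} concludes the proof, since $\eps$ is arbitrary.
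\end{proof}

From now on, $(G,c)$ is a counterexample to Proposition~\ref{prop:boost}. Let $F$ be the set of vertices that are free for $\bI$. As $\Pp[v\in\bI]=\lambda\Pp[v\in F]$, we may scale $c$ so that
\begin{equation}\label{eq:counter}
\E c(F)=D,\qquad\E c(\bI)=\lambda D,\qquad c(V)\le2x\Delta,\qquad\alpha_c(G)<\E c(\bI)+g.
\end{equation}

\subsection{A weighted form of Shearer's bound}

\begin{lemma}\label{lem:shearer}
Let $H$ be a subgraph of $G$. Let $w,\varrho>0$ and $\beta\ge0$ be functions on $V(H)$ such that $\beta_v\varrho_v^2\le c_v(\ln(\varrho_v/w_v)-2)$ whenever $\beta_v>0$. Then
\[\alpha_c(H)\ge2\sum_v\beta_v\varrho_vw_v-2\sum_{uv\in E(H)}\sqrt{\beta_u\beta_v}\,w_uw_v\ge\sum_v\beta_vw_v\big(2\varrho_v-w(N_H(v))\big).\]
\end{lemma}

\begin{proof}
We may assume that $\beta>0$. If $0\le\ell\le\ln y_0-2$, then $y_0f(y)\ge\ell(2-y/y_0)$ for all $y\ge0$. Indeed, for $y\ge y_0/2$ we have $y_0f(y)\ge y_0(\ln y-1)/y\ge\ell y_0/y$, and for smaller $y$ we use monotonicity. Apply Theorem~\ref{thm:MS} with the weights $w\sqrt\beta$, and this inequality with $y_0=\varrho_v/w_v$ and $\ell=\beta_v\varrho_v^2/c_v$. The second inequality of the lemma is AM--GM.
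\end{proof}

\subsection{The free vertices}
For $v\notin\bI$, the vertices of $B(v)=N(v)\cap\bI$ are the \emph{blockers} of $v$. Let $U_v$ be the set of neighbours of $v$ that are free for $\bI\setminus B(v)$, and put
\[\rho_v=|U_v|/D,\qquad\hr_v=\rho_v+2/z,\qquad\kappa_v=c_v/\hr_v.\]
For $u,v\notin\bI$, let $D\,\omega(u,v)$ be the number of common neighbours of $u$ and $v$ that are free for $\bI\setminus(B(u)\cup B(v))$. Adjacent vertices have $\omega=0$ and no common blocker.

Conditioning on $\bI\setminus N[v]$ gives
\begin{equation}\label{eq:void}
\Pp[v\in F,\ \rho_v\ge j]\le\Delta^{-j}\qquad(j>0).
\end{equation}
So the probability that some free vertex of $N[v]$ has $\rho\ge10$ is at most $2\Delta^{-9}$. By~\eqref{eq:counter}, this event is negligible in the sums over free vertices below, and we disregard it.

Each vertex of $\bI$ independently receives at most one \emph{label}. It receives the label $0$ with probability $q_0$, where $(1+\lambda q_0)^D=e^z$. It receives each of $\Lambda=O(L)$ \emph{positive} labels, specified later, with probability $q=x^{-\eps}$. Put $\theta=1/(\lambda qD)\sim x^{\eps-1}$. The vertices labelled $0$ have expected $c$-weight $z+o(1)$. Those with a given positive label have expected $c$-weight $1/\theta$. Let $B^+(v)$ be the set of positively labelled blockers of $v$.

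A vertex $v\notin\bI$ is \emph{stable} if $\rho_v\le1$ and no deletion of at most $s$ labelled vertices from $\bI$ adds more than $D/s$ vertices to $U_v$. This depends only on the labelled set $\bI\setminus B(v)$.

\begin{lemma}\label{lem:free}
\begin{enumerate}
\item $\E\sum_{v\in F,\,\rho_v>1}c_v\rho_v^2\le10x$.
\item The unstable free vertices have expected $c$-weight at most $x^{-\eps/3}D$.
\item $\E\sum_{a,a'\in F}c_a\omega(a,a')=O(D^2)$ and $\E\sum_{a,a'\in F}c_a\omega(a,a')^2\le x^{-1/3}D^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from~\eqref{eq:counter} and~\eqref{eq:void}.

Let $\mathcal B_a$ be the event that $a\in F$ and that, for some $K\subseteq\bI$ with $|K|\le x^{2/3}$, at least $10D$ neighbours of $a$ are free for $I_0=\bI\setminus K$. Take $K$ minimal. Then, with respect to $I_0$, each vertex of $K$ is a free neighbour of a free neighbour of $a$. Let $j\ge10$ be the integer part of the largest value of $\rho$ on the free vertices of $N[a]$, computed for $I_0$. Given $I_0$, there are at most $((j+2)D)^{2x^{2/3}}$ choices for $K$, and $I_0\cup K$ is no more likely than $I_0$. By~\eqref{eq:void},
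\[\Pp[\mathcal B_a]\le\sum_{j\ge10}(\Delta+1)\Delta^{-j}((j+2)D)^{2x^{2/3}}\le\Delta^{-8}.\]

For (b), let $a\in F$ and suppose that $\mathcal B_a$ fails. Take a maximal family of disjoint subsets of $\bI$, each of size at most $s$ and each freeing more than $D/s$ new neighbours of $a$ when deleted. Disjoint sets free disjoint sets of vertices, so the family has at most $10s$ members. If $a$ is unstable and $\rho_a\le1$, one of the at most $10s^2$ vertices in the family is labelled. This has probability $O(s^2Lx^{-\eps})$.

For (c), we have $\sum_{a'}\omega(a,a')=\sum_{v\in U_a}\rho_v\le100D$, which gives the first bound. Call a free $a'\ne a$ \emph{heavy} if $\omega(a,a')\ge x^{-1/2}$. Then $\bI\cup\{a'\}$ is $\lambda$ times as likely as $\bI$. For that set $a$ is free, and deleting $a'$ frees at least $Dx^{-1/2}$ of its neighbours. Outside $\mathcal B_a$, at most $10\sqrt x$ vertices of the independent set have this property. So the expected number of heavy vertices is at most $\lambda^{-1}(10\sqrt x\,\Pp[a\in F]+\Delta^{-6})$. Heavy vertices thus contribute $O(x^{-1/2}D^2)$ to the second sum. So do the others, by the first bound.
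\end{proof}

\subsection{Populations}
There will be $R=\lfloor(1-3\eps)L/\gamma\rfloor$ \emph{spider rounds}. Round $i$ has $k$ \emph{pivot labels} and $k+1$ \emph{populations} $V_{i,0},\dots,V_{i,k}$. Each of these populations has three \emph{seed labels} of its own. These are all the positive labels. Vertices carrying them are \emph{pivots} and \emph{seeds}.

The \emph{current labels} of $V_{i,j}$ are its seed labels, together with the $j$-th pivot label of round $i$ if $j\ge1$, and with all $k$ of them if $j=0$. Their number is $h\in\{4,k+3\}$. A \emph{pattern} of $V_{i,j}$ consists of its current labels and of $X_i=\lfloor k\gamma i\rfloor$ pivot labels from distinct earlier rounds. There is one more population, $V_0$, whose only pattern is empty. Population $p$ has $P_p$ patterns, all of size $n_p=O(L)$.

Two vertices are \emph{close} if their $c$-weights differ by a factor at most $1+\delta$. A vertex $u\notin\bI$ belongs to $V_p$ if:
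\begin{itemize}
\item it is stable, all its blockers are labelled, and at most $3z$ of them are labelled $0$;
\item the labels on $B^+(u)$ are distinct and form a pattern of $p$;
\item when $p\ne0$, we have $\rho_u\ge1-\delta$, and $u$ is close to each of its \emph{current blockers}, that is, those with a current label.
\end{itemize}
The remaining vertices of $B^+(u)$ are the \emph{prerequisites} of $u$. The populations are disjoint. For $u\in V_p$ put
\[w(u)=\frac{e^{-z\rho_u}}{DP_p}\Big(\frac\theta{\rho_u}\Big)^{n_p},\]
and let $w_p$ be the restriction of $w$ to $V_p$, extended by zero.

Section~\ref{sec:structure} needs a second weighting. Let $\theta_*=L^5\theta$, and define $z_1=\Lambda L^5+o(1)$ by $(1+\lambda q_0+\lambda\Lambda q\theta_*)^D=e^{z+z_1}$. A neighbour $b$ of $v$ is \emph{acceptable} if $c_b\ge z^{-0.1}c_v$. Let $D\rho'_v$ be the number of acceptable vertices in $U_v$. Put
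\[\bw(v)=\theta_*^{|B^+(v)|}e^{-z\rho_v-z_1\rho_v'}/D\]
provided that $v\notin\bI$ is stable, it has at most $3z$ blockers, these are all labelled, all of $B^+(v)$ is acceptable, and either $\rho_v\ge z^{-0.6}$ or $B^+(v)=\varnothing$. Otherwise put $\bw(v)=0$. For $K\subseteq\bI$, let $\bw^K(v)=\bw(v)\theta_*^{-|B^+(v)\cap K|}$.

Finally, \emph{flag} each positively labelled vertex independently with probability $\theta_*$, and let $w^\bullet(v)$ be $\bw(v)\theta_*^{-|B^+(v)|}$ if all of $B^+(v)$ is flagged, and $0$ otherwise. Flags are used only in Section~\ref{sec:tails}.

A \emph{weighting} is one of $w_p,\bw,w^\bullet$. The \emph{mass} of a set $S$ under a function $m$ is $\E\sum_{v\in S}c_vm(v)$. The next lemma moves computations from the populations to $F$.

\begin{lemma}\label{lem:transport}
Let $m_1,\dots,m_n$ be weightings with $n\le z^{16}$, and let $\phi\ge0$. For $\mathbf v=(v_1,\dots,v_n)$, repetitions allowed, write $I_0=\bI\setminus\bigcup_jB(v_j)$. Then
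\[\E\sum_{\mathbf v}\phi(I_0,\mathbf v)\prod_jm_j(v_j)\le(1+x^{-\eps/5})\,D^{-n}\,\E\sum_{\mathbf v\in F^n}\phi(\bI,\mathbf v).\]
Suppose moreover that $\mathbf v$ is $(u,u')$ or $(a,u,u')$, where $u,u'$ range over one population and $a$ is adjacent to both. Let $\psi\ge0$. The inequality remains true if we multiply
\begin{itemize}
\item the left summand by $e^{z\omega(u,u')}\theta^{-|K|}\psi(K)$, where $K=B^+(u)\cap B^+(u')$, and
\item the right summand by the expectation of $(1-\delta)^{-|K|}\psi(K)$. Here $K$ is obtained by choosing a uniform pattern, then an independent uniform vertex of $U_u$ for each of its labels, and keeping those adjacent to $u'$. If the patterns are non-empty, only pairs with $\rho_u,\rho_{u'}\ge1-\delta$ are counted.
\end{itemize}
\end{lemma}

\begin{proof}
Each $v_j$ of positive weight is free for $I_0$, and so are its blockers. The probability of the labelled set $\bI$ is that of $I_0$ times, for each removed vertex, $\lambda$ times the probability of its label and flag. Fewer than $s$ vertices are removed. By stability, recomputing $\rho$ and $\rho'$ for $I_0$ raises them by at most $1/s$. This changes the product of the weights by a factor at most $1+x^{-\eps/5}$. From now on these quantities refer to $I_0$.

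Fix $I_0$ and sum over $B(v_1),B(v_2),\dots$ in turn. At step $j$, the blockers already chosen and adjacent to $v_j$ are imposed, and the others range over $U_{v_j}$. For $w_p$, the new blockers labelled $0$ contribute at most $e^{z\rho}$. If $i$ positively labelled blockers are imposed, the new ones contribute at most $P_p(\rho/\theta)^{n_p-i}$. So the step contributes at most $(\theta/\rho)^i/D\le1/D$. For $\bw$ and $w^\bullet$, the new blockers contribute at most $e^{z\rho+z_1\rho'}$, and each imposed one a factor at most $1$.

In the second statement, $a$ shares no blocker with $u$ or $u'$. The blockers labelled $0$ of $u$ and $u'$ together form a subset of $U_u\cup U_{u'}$, so they contribute at most $e^{z(\rho_u+\rho_{u'}-\omega)}$. The step for $u'$ has $i=|K|$.
\end{proof}

For one vertex this computation is essentially exact. Fix $\bI\setminus B(u)$ so that $u$ is stable and, for $p\ne0$, $\rho_u\ge1-\delta$. Ignore the closeness condition for $w_p$, and the last condition for $\bw$. Then:
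\begin{equation}\label{eq:single}
\parbox{0.85\textwidth}{the sum over $B(u)$ is at least $(1-1/x)/D$, and for $w_p$ each vertex of $B^+(u)$ is uniform in $U_u$.}
\end{equation}
The loss comes from the distinctness of the blockers, and from the cutoff at $3z$, which costs at most $e^{-z}$ by Chernoff's bound. In particular, by Lemma~\ref{lem:free}(b), $V_0$ has mass at least $1-x^{-\eps/4}$ under $w$.

\subsection{Upper tails}\label{sec:tails}

\begin{lemma}\label{lem:tail}
Let $m_1,m_2$ be weightings, $V_p$ a population, and $r\le z^{15}$. For $m_1(u)>0$ and $a\in V_p\cup\{u\}$, let $S$ be $N(u)\cap N(a)$. Alternatively, restrict to $\omega(u,a)>0$ and let $S$ be $N(u)\setminus N(a)$, or $N(a)$. Let $D\nu$ be the number of vertices of $S$ that are free for $\bI\setminus(B(u)\cup B(a))$. Then
\[\E\sum_{u,a}c_um_1(u)\Big(\frac{m_2(S)}{(1+z^{-2})\nu+z^{-20}}\Big)^r\le e^{z^2}(1+z^{-2})^{-r}.\]
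\end{lemma}

\begin{proof}
If $a\ne u$, insert the factor $w(a)\ge e^{-z^2/2}$. Expand the power and apply Lemma~\ref{lem:transport}. Passing to $I_0$ raises $\nu$ by at most $1/s$, so the denominator is at least $1+z^{-2}$ times the new value of $\nu$. On the right side, the $r$ vertices of $S$ therefore contribute at most $(1+z^{-2})^{-r}$. Only vertices $a$ having a common free neighbour with $u$ contribute, and there are at most $100D^2$ of them.
\end{proof}

Two vertices $u,a$ of one population are \emph{partners} if $\omega(u,a)\ge\eta$; we allow $u=a$. If also $\rho_u\le\omega(u,a)+z^{-0.8}$, then $u$ is a \emph{twin} of $a$. A vertex $u\in V_p$ is \emph{ordinary} if, for all its partners $a$,
\begin{equation}\label{eq:ordinary}
m(N(u))\le\rho_u+1/z,\qquad m(N(a))\le2,\qquad m(N(u)\setminus N(a))\le\rho_u-\omega(u,a)+1/z,
\end{equation}
where $m$ is $w_p$ or any $\bw^K$ with $|K|\le z^{10}$. A vertex with $\bw(u)>0$ is \emph{$\bw$-ordinary} if the first inequality holds for all these $\bw^K$.

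Conditioning on $K$ being flagged, Jensen's inequality shows that the expectation of $w^\bullet(S)^r$ over the flags is at least $\theta_*^{|K|}\bw^K(S)^r$. Lemma~\ref{lem:tail} with $r=z^{13}$ now shows that the non-ordinary vertices have mass at most $e^{-z^2}$ under $w_p$. The same holds for the vertices that are not $\bw$-ordinary, under $\bw$.

\section{The structure of a counterexample}\label{sec:structure}

\subsection{Degrees and weights}
For $v\in F$, let $D\bar\rho_v$ be the number of free neighbours of $v$ that are close to $v$.

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item For $t\ge1/z$, we have $\E\sum_{v\in F,\,\rho_v\le t}c_v\le2tD$.
\item $\E\sum_{v\in F}c_v(1-\bar\rho_v)_+\le\delta^2D$.
\item $\E\sum_{uv\in E(G[F])}|\kappa_u-\kappa_v|\le z^{-1/3}D^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:counter}, $\E\alpha_c(G[F])\le g$. For (a), apply Lemma~\ref{lem:shearer} to the free vertices with $\rho\le t$, taking $w=1/D$, $\varrho=t$ and $\beta=c(\ln(tD)-2)/t^2$.

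For (b), apply it to the free vertices with $\rho\le1$, taking $w=1/D$, $\varrho=1$ and $\beta=c(\ln D-2)$. If $u,v$ are not close, then $2\sqrt{c_uc_v}\le(1-\delta^2/10)(c_u+c_v)$. Hence
\[g\ge\frac{\ln D-2}D\,\E\sum_{v\in F,\,\rho_v\le1}c_v\Big(1+\frac{\delta^2}{10}(1-\bar\rho_v)\Big).\]
As $g\le(1+1/C)\ln D$, the claim follows using Lemma~\ref{lem:free}(a).

For (c), deleting the vertices labelled $0$ from $\bI$ frees $V_0$, so $\E\alpha_c(G[V_0])\le z+g+o(1)$. Apply Lemma~\ref{lem:shearer} to $G[V_0]$ with $\varrho=\hr$ and $\beta=z\kappa$, and bound the sum over edges by Lemma~\ref{lem:transport}. Passing to $I_0$ changes $\kappa$ by a factor $1+O(z/s)$. We obtain
\[2D^{-2}\,\E\sum_{uv\in E(G[F])}\sqrt{\kappa_u\kappa_v}\ge1-O(L/z).\]
Also $D^{-2}\E\sum_{uv}(\kappa_u+\kappa_v)=D^{-1}\E\sum_{v\in F}\kappa_v\rho_v\le1$. So $D^{-2}\E\sum_{uv}(\sqrt{\kappa_u}-\sqrt{\kappa_v})^2=O(L/z)$, and Cauchy--Schwarz gives (c).
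\end{proof}

By~\eqref{eq:single} and part (b), every population has mass at least $1-O_k(\delta)$. Put $\ell_v=z\hr_v+z_1\rho'_v$. We also have
\begin{equation}\label{eq:farvalue}
\E\sum_v\kappa_v\ell_v\bw(v)\ge z+z_1-o(1).
\end{equation}
To see this, note that $\kappa_v\ell_v=(z+z_1)c_v-z_1\kappa_v(\hr_v-\rho'_v)$. By part (a), the last condition in the definition of $\bw$ removes mass $O(z_1z^{-1.2})=o(1/z)$. So by~\eqref{eq:single} it suffices to show that $\E\sum_{v\in F}\kappa_v(\hr_v-\rho_v')=O(z^{-0.1}D)$. The term $2/z$ in $\hr$ is handled by part (a). Next, if $b\in U_v$ is not acceptable, then either $\kappa_v\le2(\kappa_v-\kappa_b)$, or $\kappa_v\le2\kappa_b$ and $\rho_b\le22z^{-0.1}$. Parts (c) and (a) bound these two cases, respectively.

\subsection{Partners}

\begin{lemma}\label{lem:clean}
Each population $V_p$ has a subset $V_p'$, determined by the labelled set $\bI$, such that $V_p\setminus V_p'$ has mass at most $\gamma$, and each vertex of $V_p'$ has at most $z^6$ twins and at most $e^{3L^3}$ partners in $V_p'$.
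\end{lemma}

\begin{proof}
Vertices with $\rho<\eta/2$ have no partners, and we keep them. The others have $\kappa_u=\Theta(c_u)$. Call such a vertex $u$ \emph{tame} if it is ordinary and:
\begin{enumerate}[label=(\roman*)]
\item at most $\eta D/3$ vertices $v\in U_u$ have $c_v/c_u\notin[1/x,x]$;
\item the sum of $\kappa_v(w_p(v)+\bw(v))$ over $v\in N(u)$ with $\kappa_v>(1+1/L)\kappa_u$ is at most $z^{-1/4}c_u$;
\item each $b\in B^+(u)$ has $c_b\le Lc_u$ and $w_p(N(b))\le L^2\theta$.
\end{enumerate}
The vertices that fail have mass $o(1)$, by Markov's inequality. Indeed, each neighbour $v$ or $b$ counted against (i), (ii) or the first half of (iii) has its $\kappa$-value differing from $\kappa_u$ by a factor at least $1+1/L$. So Lemmas~\ref{lem:transport} and~\ref{lem:regular}(c) apply. For the second half of (iii), Lemmas~\ref{lem:transport} and~\ref{lem:free}(c) give $\E\sum_uc_uw_p(u)\sum_{b\in B^+(u)}w_p(N(b))/\theta=O(L)$. Discard the failing vertices.

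The \emph{type} of $u$ is $(\lfloor\log_2w(u)\rfloor,\lfloor\log_2c_u\rfloor)$. By (i) and stability, the $c$-weights of tame partners differ by a factor at most $x^2$. So the tame partners of a tame vertex have $O(zL)$ types.

A \emph{cluster} with \emph{centre} $a\in V_p$ is an independent set $\cC$ of tame vertices of one type. It is either \emph{small}, consisting of $n=z^2L^2$ twins of $a$, or \emph{large}, consisting of $n=e^{L^3}$ partners of $a$. Remove a maximal family of disjoint clusters, and let $V_p'$ be what remains. Any $n^2$ vertices of $G$ include $n$ independent ones, so the bounds on twins and partners hold.

It remains to show that the clusters have mass at most $\gamma/2$. Suppose not, and keep only the clusters of one kind, with mass at least $\gamma/4$. We shall contradict~\eqref{eq:counter}.

\medskip\noindent\emph{Step 1: freeing many vertices.}
Make each cluster \emph{active} independently with probability $z^{-2}w(\cC)$. This is less than $1$, since members have $w\le e^{-z\eta/2}$. An active small cluster \emph{marks} all of $K_\cC=\bigcup_{u\in\cC}B^+(u)$. For a large cluster, put $K_\cC=\varnothing$. By (iii), a vertex is marked in this way with probability at most $2L^4\theta$. Using further independent coins, we arrange that each positively labelled vertex is marked with probability exactly $\theta_*$. Put
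\[w_*(v)=\bw(v)\,\frac{\mathbf 1[B^+(v)\text{ is marked}]}{\Pp[B^+(v)\text{ is marked}]},\]
where probabilities are conditional on the labelled set $\bI$.

Harris's inequality gives $w_*(v)\le e^{-z\rho_v-z_1\rho_v'}/D$. It also gives the following. Suppose that we condition on the outcomes of some coins and activations, and that the successful ones mark the set $K$. Then the conditional expectation of $w_*(v)$ is at most $\bw^K(v)$.

Let $v$ be $\bw$-ordinary, and expand $w_*(N(v))^r$ with $r=z^3$. For each successive factor, examine the variables covering each of its blockers until a successful one is found. The set $K$ never has more than $z^{10}$ vertices. Hence $\E\,w_*(N(v))^r\le(\rho_v+1/z)^r$, and $w_*(N(v))>\hr_v$ has probability at most $e^{-z^2/3}$. This is negligible even after multiplication by $w_*(v)/\bw(v)\le\theta_*^{-3z}$.

For a cluster with centre $a$, let $c_\cC=\max_{u\in\cC}c_u$ and $S_\cC=\{v\in N(a):\kappa_v\le z^{3/4}c_\cC\}$. Let $H$ consist of the vertices with $w_*(v)>0$ and $w_*(N(v))\le\hr_v$ that lie in no $S_\cC$ with $\cC$ active. By~\eqref{eq:ordinary}, the sets $S_\cC$ remove at most $\E\sum_\cC z^{-2}w(\cC)\cdot O(z^{7/4}c_\cC)=o(1)$ from~\eqref{eq:farvalue}. Thus
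\begin{equation}\label{eq:H}
\E\sum_{v\in H}\kappa_v\ell_vw_*(v)\ge z+z_1-o(1).
\end{equation}
Delete from $\bI$ all vertices that are marked or labelled $0$. This frees $H$, at an expected cost of $z+z_1+o(1)$.

\medskip\noindent\emph{Step 2: cheap vertices.}
At an additional cost $O(L)$, we find an independent set $A$ of free vertices such that
\begin{equation}\label{eq:cheap}
\E c(A)=\Theta(L^2),\qquad\E\sum_{u\in A}\ \sum_{v\in N(u)\cap H}\kappa_vw_*(v)\le(1-\eta/2)\,\E c(A).
\end{equation}

Suppose first that the clusters are small. The members of active clusters are free and have expected $c$-weight $\Theta(L^2)$. Let $A$ consist of those with no neighbour in another active cluster. A member $u$ lies in an active cluster with probability at most $2L^2w(u)$. By~\eqref{eq:ordinary} and (ii),
\[\sum_{u\in N(\cC)}c_uw_p(u)=O\big(c_\cC(1+nz^{-0.8}+nz^{-1/4})\big).\]
So the expected weight lost in forming $A$ is $O(L^4z^{-1/4})=o(1)$.

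Now condition on $\cC$ being active, and let $u\in\cC$. A vertex $v$ with $\bw(v)>0$ and a blocker $b\in K_\cC$ has $\kappa_v\le z^{0.7}c_b\le z^{3/4}c_\cC$. So the neighbours of $u$ with $\kappa_v>z^{3/4}c_\cC$ are unaffected by the conditioning, and contribute at most $z^{-1/4}c_u$ by (ii). The other neighbours of $u$ in $H$ lie outside $N(a)$. By~\eqref{eq:ordinary}, they contribute at most $z^{3/4}c_\cC\cdot2z^{-0.8}=o(c_u)$. This proves~\eqref{eq:cheap}.

Suppose next that the clusters are large. With fresh coins, delete each positively labelled vertex with probability $\theta$; this costs $O(L)$. For $u\in\cC$, put $y(u)=w(u)/(z^{-2}w(\cC)\theta^{n_p})$ if $\cC$ is active and these coins delete all of $B^+(u)$. Otherwise put $y(u)=0$. Then $\E y(u)=w(u)$ and $y(u)\le e^{-L^3/2}$.

Adjacent members lie in different clusters and have no common blocker, so $\E\sum_uc_uy(u)y(N(u))=O(1)$. Hence the members with $y(N(u))>\sqrt L$ have mass $o(1)$ under $y$. Apply Theorem~\ref{thm:MS} with the weights $y$, and thin the result. We get an independent set $A$ that contains each other member $u$ with probability exactly $L^2y(u)$, and no further vertex. It is independent of the marks. For $u\in A$, by~\eqref{eq:ordinary} and (ii), the inner sum in~\eqref{eq:cheap} has expectation at most
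\[(1+1/L)\kappa_u(\rho_u-\eta+1/z)+z^{-1/4}c_u\le(1-\eta/2)c_u.\]
This proves~\eqref{eq:cheap} again.

\medskip\noindent\emph{Step 3: the contradiction.}
Remove $A$ from $H$. This preserves~\eqref{eq:H}, since $w_*\le e^{-z\eta/2}$ on $A$. Let $A'$ contain each vertex of $A$ independently with probability $\eta/2$. Put $m_v=-|N(v)\cap A|\ln(1-\eta/2)$. Put $w'(v)=w_*(v)e^{m_v}$ on $H\setminus N(A')$, and $w'(v)=0$ elsewhere.

Averaging over $A'$ turns $w'(v)$ into $w_*(v)$ on $H$. As $G$ is triangle-free, it also turns $w'(u)w'(v)$ into $w_*(u)w_*(v)$ on each edge of $H$. Apply Lemma~\ref{lem:shearer} to $H\setminus N(A')$ with the weights $w'$, $\varrho=\hr$ and $\beta=c(\ell-m)_+/\hr^2$. It yields an independent set of expected weight at least $\E\sum_{v\in H}\kappa_v(\ell_v-m_v)w_*(v)$.

Add this set and $A'$ to what remains of $\bI$. By~\eqref{eq:H} and~\eqref{eq:cheap}, the expected gain over $\bI$ is at least
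\[\big(\tfrac\eta2+(1-\tfrac\eta2)\ln(1-\tfrac\eta2)\big)\E c(A)-O(L)=\Omega(L^2)>g.\qedhere\]
\end{proof}

\section{Enlarging the independent set}\label{sec:process}

\subsection{The process}
We maintain an independent set, initially $\bI$, and a set of \emph{alive} vertices, initially the union of the populations. An alive vertex has a weight $W(u)$, initially $w(u)$, and a dead one has weight $0$. Write $W_p$ for the restriction of $W$ to $V_p$.

First remove from the independent set all vertices labelled $0$. Then perform $z\lfloor z+(C-\eps)L\rfloor$ \emph{plain rounds}, each taking time $1/z$, followed by the $R$ spider rounds. At time $z$, kill the vertices of all the sets $V_p\setminus V_p'$.

In a plain round, the \emph{current population} is $V_0$, and all alive vertices are \emph{passengers}. In spider round $i$, the current populations are $V_{i,0},\dots,V_{i,k}$, and the passengers are the alive vertices of later populations. A population is killed once its last round is over. A passenger has at most one prerequisite in each round.

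\medskip\noindent\emph{Tests.}
At the start of a round, kill simultaneously every alive vertex $a$ that fails one of the following conditions for some current population $p$:
\begin{align}
W_p(N(a)\cap N(a'))&\le(1+z^{-2})\omega(a,a')+z^{-20}\quad\text{for every alive $a'$, including $a'=a$};\tag{T1}\\
\sum_bW_p(N(a)\cap N(b))^2&\le\tau\theta.\tag{T2}
\end{align}
Condition (T2) applies only in spider rounds, and $b$ ranges over the vertices with a current label of $p$.

\medskip\noindent\emph{Moves.}
Each round has a set of \emph{moves} $\sigma$, with \emph{members} and \emph{intensities} $\mu(\sigma)$. A move \emph{hits} $a$ if it has a member in $N[a]$. In a plain round, a move is a single vertex $u\in V_0$, with intensity $W(u)/z$, and we set $\Gamma_a=(\rho_a+3z^{-2})/z$.

In a spider round, set $\Gamma_a=(k+1)\gamma(1+\gamma)$. For $u,u'$ in one current population $p$, let $i(u,u')$ be their number of common current blockers. Discard $u$ if
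\begin{equation}\label{eq:prune}
\sum_{u'\text{ not a twin of }u,\ i(u,u')\ge2}W_p(u')\,\theta^{-i(u,u')}>\tau/2.
\end{equation}
With the remaining vertices, define $\varphi_p(b)=W_p(N(b))/\theta$. Let $W'(u)$ be $W(u)$ divided by $\prod_b\max(1,\varphi_p(b))$, the product being over the current blockers of $u$. Discarded vertices have $W'=0$.

A \emph{spider} is a tuple $\sigma=(u_0,\dots,u_k)$ with $u_j\in V_{i,j}$ such that, for each $j\ge1$, the \emph{leg} $u_j$ and the \emph{body} $u_0$ have the same blocker with the $j$-th pivot label. It \emph{uses} the current blockers of its members, namely $k$ pivots and $3(k+1)$ seeds. Its intensity is
\[\mu(\sigma)=\gamma W'(u_0)\prod_{j=1}^k\frac{W'(u_j)}\theta.\]
The spiders using a given pivot have total intensity at most $\gamma\theta$. We bring this total to exactly $\gamma\theta$ by adding an \emph{idle} move, which has no members and uses only that pivot.

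\medskip\noindent\emph{Sampling.}
Let $Z$ contain each seed of the round independently with probability $\theta'=\gamma^2\theta$. If $\sigma$ uses $j$ seeds, put $\mu_Z(\sigma)=\mu(\sigma)\theta'^{-j}$ when they all lie in $Z$, and $\mu_Z(\sigma)=0$ otherwise. Sample a Poisson process of moves with intensity $\mu_Z$. Repeated copies of a move count as different sampled moves.

A sampled move is \emph{successful} if its members are pairwise non-adjacent and no other sampled move hits any of them. It is \emph{valid} if no other sampled move shares two seeds with it. Remove from the independent set all of $Z$, and the pivots of all sampled moves. Insert the members of the successful moves.

Write $\mu(a)$ for the intensity of the moves hitting $a$, and $\mu(a,a')$ for that of the moves hitting both $a$ and $a'$; likewise for $\mu_Z$. A passenger $a$ stays alive if:
\begin{itemize}
\item $\mu_Z(a)\le\Gamma_a$, no sampled move hits $a$, and an independent coin with success probability $e^{\mu_Z(a)-\Gamma_a}$ succeeds;
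\item its prerequisite in this round, if any, is used by a valid move.
\end{itemize}
Its weight is then multiplied by $e^{\Gamma_a}$, and also by $1/(\gamma\theta)$ if it has a prerequisite in this round.

An inserted vertex has lost all its blockers and has no previously inserted neighbour. So the set remains independent. Moreover, at all times
\begin{equation}\label{eq:atoms}
W(u)\le2x^{-\eps}\quad(u\in V_0),\qquad W(u)\le x^{1-3\eps}\theta^h\quad(u\in V_{i,j}).
\end{equation}
The first bound is immediate. For the second, $X=X_i$ is a mode of the binomial distribution with parameters $i-1$ and $k\gamma$. Thus $P_p\gamma^X=\binom{i-1}X(k\gamma)^X\ge e^{k\gamma(i-1-X)}/i$. Therefore
\[W(u)\le O(L)\,x^{-\eps}\theta^h\exp\big(i\gamma(1+O_k(\delta))\big),\]
and $i\gamma\le(1-3\eps)L$.

\subsection{One round}
In this subsection we condition on the state after the tests. Consider a spider round. For a set $K$ of seeds and pivots, let $W'_j[K]$ be the $W'$-weight of the vertices of $V_{i,j}$ adjacent to all of $K$. Let $\mu[K]$ be the intensity of the moves using all of $K$. By the normalisation, \eqref{eq:prune}, \eqref{eq:atoms} and the bound $z^6$ on twins,
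\begin{equation}\label{eq:spread}
W_j'[K]\le\begin{cases}\theta&\text{if }|K|=1,\\\tau\theta^{|K|}&\text{if }2\le|K|<h,\\x\theta^{|K|}&\text{if }|K|=h.\end{cases}
\end{equation}
In particular, the spiders with a given member $u$ have intensity at most $\gamma W'(u)$. Also,
\begin{equation}\label{eq:cond}
\parbox{0.85\textwidth}{those that further use a given vertex not adjacent to $u$ have intensity at most $\gamma W'(u)\cdot\tau\theta$.}
\end{equation}
Let $\mu(a;b)$ be the intensity of the moves that hit $a$ and use $b$.

\begin{lemma}\label{lem:spider}
Let $a,a'$ be alive in a spider round.
\begin{enumerate}
\item We have $\mu[\{b\}]\le\gamma\theta$. If $|K|\ge2$, and $K$ consists either of seeds only or of at most three pivots and two seeds, then $\mu[K]\le\tau\theta^{|K|}$.
\item If $a,a'$ are passengers, then $\mu(a)\le(k+1)\gamma(1+2z^{-2})$ and $\mu(a,a')\le(k+1)\gamma\big((1+z^{-2})\omega(a,a')+z^{-20}\big)+O(\tau)$.
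\item If $a$ is a passenger, then $\sum_b\mu(a;b)^2=O(\tau\theta)$, and $\mu(a;b)=O(\tau\theta)$ when $b\in N(a)$.
\item Let $\cF$ be a family of moves hitting a passenger $a$, and $Z_0$ a set of $O(1)$ seeds. Given that $Z_0\subseteq Z$,
\[\E\big(\mu_Z(\cF)-\mu(\cF)\big)_+=O\Big(\sqrt\tau+\sum_{b\in Z_0}\mu(a;b)/\theta\Big).\]
\end{enumerate}
The bound on $\mu(a)$ and part (c) also hold for a current vertex $a$, counting only moves with a member in $N(a)$.
\end{lemma}

\begin{proof}
(a) Let $K_j$ be the set of seeds of $K$ belonging to leg $j$. Given its pivot, that leg contributes a factor at most $1$ if $K_j=\varnothing$, and at most $\tau\theta^{|K_j|}$ if $|K_j|\in\{1,2\}$. When $K$ has no pivot, we may instead sum over the leg first. This gives $\theta^{|K_j|-1}$, times $\tau$ if $|K_j|\ge2$, and prescribes one pivot of the body.

Do this for each leg with $|K_j|=3$. If the body still has no prescribed blocker, do it for one leg with $K_j\ne\varnothing$. The body is now bounded by~\eqref{eq:spread}. The factors $\theta$ multiply to $\theta^{|K|}$, and at least one factor $\tau$ appears when $|K|\ge2$. The factor $x$ appears only if all $k$ legs gave a factor $\tau$, and $x\tau^k\le\tau$.

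(b) Use (T1) for $\mu(a)$, and for the moves in which one member is adjacent to both $a$ and $a'$. If two different legs are involved, the intensity is $O(\tau)$ by~\eqref{eq:spread}. If the body and leg $j$ are involved, it is at most $\theta^{-1}\sum_bW_{i,0}(N(a)\cap N(b))\,W_{i,j}(N(a')\cap N(b))$, or the same with $a,a'$ exchanged. This is at most $\tau$ by (T2) and Cauchy--Schwarz.

(c) By~\eqref{eq:cond}, $\mu(a;b)\le\gamma\sum_jW_{i,j}(N(a)\cap N(b))+O(\tau\theta)$. Now use (T2) and $\sum_b\mu(a;b)=O(1)$. If $b\in N(a)$, then $N(a)\cap N(b)=\varnothing$.

(d) Let $\mu[\cF,K]$ be the intensity of the moves of $\cF$ using $K$. The moves avoiding $Z_0$ contribute a random variable with mean at most $\mu(\cF)$. Its variance is at most $\sum_{K\ne\varnothing}\mu[\cF,K]^2\theta'^{-|K|}$, where $K$ ranges over sets of seeds. This is $O(\tau)$: use (c) for $|K|=1$, and (a) with $\sum_K\mu[\cF,K]=O(1)$ for $|K|\ge2$. The other moves contribute, in expectation, at most $\sum_{\varnothing\ne K\subseteq Z_0}\mu[\cF,K]\theta'^{-|K|}$. By (a), this is within the stated bound.
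\end{proof}

In a plain round $\mu_Z=\mu$. There (T1) and~\eqref{eq:atoms} give, for distinct $a,a'$,
\begin{equation}\label{eq:plain}
\mu(a)\le\Gamma_a,\qquad\mu(a,a')\le\big((1+z^{-2})\omega(a,a')+2z^{-20}\big)/z.
\end{equation}

Let $\xi_a$ be the factor by which a round multiplies $W(a)$, with $\xi_a=0$ if $a$ dies. Two passengers become \emph{entangled} in the round if $\mu_Z(a,a')>2z^{-20}$, or if their prerequisites are used by valid moves that coincide or share a seed.

\begin{lemma}\label{lem:round}
Let $A$ be a set of passengers, and $\xi_A=\prod_{a\in A}\xi_a$. Let $j$ be the number of vertices of $A$ with a prerequisite in this round, minus the number of distinct such prerequisites.
\begin{enumerate}
\item $1-O(\sqrt\tau)\le\E\xi_a\le1$.
\item If $|A|\le3$, then $\E\xi_A\le(1+O(\sqrt\tau))(\gamma\theta)^{-j}\exp\sum_{\{a,a'\}\subseteq A}\mu(a,a')$.
\item If $|A|\le3$, $j=0$ and $a,a'\in A$ have $\omega(a,a')\le z^{-20}$, then $\E[\xi_A;\ a,a'\text{ entangled}]=O(z^{20}\sqrt\tau)$.
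\item If $j=0$, then $\E[\xi_A;\text{ no two vertices of $A$ entangled}]\le\exp(|A|^2z^{-20})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta_a$ be $e^{\Gamma_a}$ times the indicator of the first survival condition. Given $Z$, its mean is $\mathbf1[\mu_Z(a)\le\Gamma_a]$. By Bonferroni's inequality,
\begin{equation}\label{eq:bonf}
\E\Big[\prod_{a\in A}\zeta_a\Bigm|Z\Big]\le\exp\sum_{\{a,a'\}\subseteq A}\mu_Z(a,a').
\end{equation}
With~\eqref{eq:plain}, this settles plain rounds.

In a spider round, we sum over systems of distinct valid moves, called \emph{witnesses}, that cover the prerequisites. By the Mecke formula, a system has weight $\prod\mu(\sigma)$, times $1/\theta'$ for each repeated use of a seed. The remaining expectation is taken with the witnesses \emph{planted}: their seeds lie in $Z$, and they are added to the Poisson process. Planting moves cannot increase $\zeta_a$ once $Z$ is given.

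Call a system \emph{generic} if each prerequisite has its own witness and the seed sets are disjoint. With $m$ distinct prerequisites, the generic systems have total weight at most $(\gamma\theta)^m$. Together with~\eqref{eq:bonf}, this proves (d) and the upper bound in (a).

Let $|A|\le3$, and choose the witnesses one by one. By validity, each uses at most two seeds of the earlier ones. So Lemma~\ref{lem:spider}(a) shows that the non-generic systems have weight $O(\tau\theta^m)$.

Next, choose a move using a given pivot with probability proportional to $\mu$. It uses any given seed with probability $O(\tau\theta)$. So, averaged over generic systems, the bound in Lemma~\ref{lem:spider}(d) is $O(\sqrt\tau)$. Apply this to the moves hitting both $a$ and $a'$. As the $\zeta_a$ are bounded, \eqref{eq:bonf} gives (b). For (c), we have $\mu(a,a')\le z^{-20}$, and we apply Markov's inequality.

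For the lower bound in (a), plant a move $\sigma$ using the prerequisite $b$, if there is one. We have $\mu_Z(a)>\Gamma_a$ with probability $O(\sqrt\tau)$. The move $\sigma$ hits $a$ with probability $O(\tau)$, by Lemma~\ref{lem:spider}(c). By Lemma~\ref{lem:spider}(a), the expected number of other sampled moves sharing two seeds with $\sigma$ is $O(\tau)$. The expected number that use $b$ and share at most one seed with $\sigma$ is $O(\theta)$. Outside these events, $\sigma$ is valid and is the only sampled move using $b$.
\end{proof}

\subsection{Few vertices are discarded}
Vertices $u,u'$ of one population are \emph{related} if they are equal, or $\omega(u,u')>z^{-20}$, or they share a positively labelled blocker, or they became entangled in an earlier round. For a current population $p$, let $Q(a)$ be the sum of $W_p(u)W_p(u')$ over related $u,u'\in N(a)$.

\begin{lemma}\label{lem:pairs}
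At the start of each round, for each current population $p$, the following hold; the last three concern spider rounds.
\begin{enumerate}
\item $\E\sum_ac_aW(a)Q(a)\le x^{-\eps/4}$.
\item $\E\sum_ac_aW(a)\sum_bW_p(N(a)\cap N(b))^2/\theta\le x^{-1/5}$, with $b$ as in \textup{(T2)}.
\item If $\Sigma(u)$ is the left side of~\eqref{eq:prune}, then $\E\sum_uc_uW_p(u)\Sigma(u)\le x^{-1/5}$.
\item For each current label, $\E\sum_bc_bW_p(N(b))^2/\theta\le1+O_k(\delta)$, where $b$ ranges over the vertices with that label.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\ne u'$ lie in $V_p$, with $j$ common prerequisites, and put $\omega=\omega(u,u')$. Let $a$ be adjacent to both. Iterate Lemma~\ref{lem:round}, using~\eqref{eq:plain} and Lemma~\ref{lem:spider}(b). Given the labelled set $\bI$, we obtain
\begin{equation}\label{eq:moment}
\E[W(a)W(u)W(u')]\le(1+o(1))\,w(a)w(u)w(u')\,e^{(z+C'L)\omega}(\gamma\theta)^{-j},
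\end{equation}
where $C'=C+k+1$. Before time $z$ we may take $C'=0$. The same bound holds with $a$ omitted. Also $\E[W(a)W(u)]\le(1+o(1))w(a)w(u)$.

If $\omega\le z^{-20}$ and $j=0$, then by Lemma~\ref{lem:round}(c) the event that $u,u'$ have become entangled contributes at most $x^{-\eps/3}w(a)w(u)w(u')$. By Lemma~\ref{lem:transport}, such terms add up to $O(x^{-\eps/3})$ in (a). The remaining terms are of three kinds.

\emph{The vertex $u'$ equals $u$ or, from time $z$ on, is a twin of $u$.} There are at most $z^6+1$ choices of $u'$, and we bound $W(u')$ by~\eqref{eq:atoms}. This contributes $O(z^6x^{-\eps})$ to (a), at most $1/x$ to (b) and (d), and nothing to (c).

\emph{The vertex $u'$ is another partner of $u$, from time $z$ on.} Then $w(u')e^{z\omega}\le e^{-z^{0.2}}$, and there are at most $e^{3L^3}$ choices of $u'$. All other factors are $e^{O(L^2)}$. As $z^{0.2}=L^{20}$, these terms are negligible.

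\emph{All other pairs.} Apply~\eqref{eq:moment} and the second statement of Lemma~\ref{lem:transport}. We are left with free $u,u'$, where $\omega\le2\eta$ unless $C'=0$ and $n_p=0$. Each of the $n_p$ labels is shared with probability at most $2\omega$, and then gives a factor at most $2/\gamma$. The terms with at least $m\in\{0,1,2\}$ shared labels thus receive a total factor at most
\[(4n_p\omega/\gamma)^m\exp\big((C'L+4n_p/\gamma)\omega\big)\le x^{1/20}\omega^m,\]
by the choice of $\eta$. In (a), we also use $1\le z^{20}\omega$ when $\omega>z^{-20}$. Counting $4$-cycles in two ways gives, for $a\in F$,
\[D^{-1}\sum_{u,u'\in U_a}\omega(u,u')=\sum_{a'\in F}\omega(a,a')^2.\]
So Lemma~\ref{lem:free}(c) bounds these terms by $x^{-1/4}$ in (a), (b) and (c); we take $m=2$ for (c).

For (d), keep the shared blocker $b$ explicit. The other factors multiply to at most $1+x^{1/20}\omega$, so the terms add up to at most
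\[(1+o(1))(1-\delta)^{-2}D^{-3}\,\E\sum_{b\in F}c_b\sum_{u,u'\in U_b}\big(1+x^{1/20}\omega(u,u')\big).\]
By Lemma~\ref{lem:free}(a) and (c), this is $1+O_k(\delta)$.
\end{proof}

\begin{lemma}\label{lem:tests}
In each round, the vertices killed by the tests have mass at most $x^{-\eps/5}$ under $W$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:pairs}(b) and Markov's inequality handle (T2). By Lemma~\ref{lem:pairs}(a), the vertices with $Q(a)>z^{-50}$ have mass at most $z^{50}x^{-\eps/4}$.

Suppose that $Q(a)\le z^{-50}$ and that (T1) fails for $a'$. Let $S=N(a)\cap N(a')$, let $T$ be the right side of (T1), and let $r=z^5$. The pairwise unrelated $r$-tuples of $S$ have total $W_p$-weight at least
\[W_p(S)^r-\tbinom r2Q(a)W_p(S)^{r-2}\ge T^r/2.\]
There are fewer than $3z^2$ rounds. So, by Lemma~\ref{lem:round}(d), the expected weight of these tuples given the labelled set $\bI$ is at most $2w_p(S)^r$. This failure therefore has conditional probability at most $4(w_p(S)/T)^r$. Finally $W(a)\le e^{z^2}w(a)$, so Lemma~\ref{lem:tail} bounds the mass of these vertices by $e^{-z^2}$.
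\end{proof}

\subsection{Proof of Proposition~\ref{prop:boost}}
By Lemmas~\ref{lem:round}(a), \ref{lem:tests} and~\ref{lem:clean}, we have the following lower bounds on masses under $W$, after the tests. Before time $z$, the population $V_0$ has mass at least $1-x^{-\eps/6}$. In later plain rounds it has mass at least $1-2\gamma$. In a spider round, each current population has mass at least $1-O_k(\delta)$. All these masses are at most $1+o(1)$.

\medskip\noindent\emph{Plain rounds.}
A sampled move is successful with probability at least $1-2/z$. So the plain rounds insert expected $c$-weight at least
\[z+(1-2\gamma)(C-\eps)L-O(1)\ge z+(C-2\eps)L-O(1).\]
The initial removal of the vertices labelled $0$ costs $z+o(1)$.

\medskip\noindent\emph{Spider rounds.}
By Lemma~\ref{lem:pairs}(c), rule~\eqref{eq:prune} discards mass $o(1)$. Fix a current population $p$ and one of its current labels, and let $b$ range over the vertices with that label. Then $\E\sum_bc_b\theta=1$. By closeness, $\E\sum_bc_b\theta\varphi_p(b)\ge1-O_k(\delta)$. Lemma~\ref{lem:pairs}(d) now gives
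\[\E\sum_bc_b\theta(\varphi_p(b)-1)^2=O_k(\delta).\]
By Cauchy--Schwarz, the passage from $W$ to $W'$ loses mass $O_k(\sqrt\delta)$. Hence $\E\sum_bc_b(\theta-W'_j[\{b\}])=O_k(\sqrt\delta)$ for each leg $j$, where $b$ ranges over its pivots. We use $\prod_jt_j\ge1-\sum_j(1-t_j)$ for $t_j\in[0,1]$, together with $W_0'[\{b\}]\le\theta$, to obtain
\[\E\sum_{\sigma\text{ spider}}\mu(\sigma)\,c_{u_0}\ge\gamma\big(1-O_k(\sqrt\delta)\big).\]
Each leg has $c$-weight within a factor $(1+\delta)^2$ of that of the body. So the members of the sampled spiders have expected total weight at least $(k+1)\gamma(1-O_k(\sqrt\delta))$.

We next bound the unsuccessful spiders. The body and a leg share a blocker, so they are not adjacent. Fix a member $u$. By~\eqref{eq:spread} and (T1), the spiders in which $u$ is a leg adjacent to another leg have intensity $O(\tau)W'(u)$.

Now plant a spider $\sigma$ containing $u$. Any other sampled move containing $u$ shares three seeds with $\sigma$, and the expected number of these is $O(\tau)$. By Lemma~\ref{lem:spider}, the expected number of other sampled moves with a member in $N(u)$ is at most
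\[2(k+1)\gamma+O(\tau)+\sum_{b\text{ a seed of }\sigma}\mu(u;b)/\theta'.\]
Summed against $\mu(\sigma)$ over $\sigma\ni u$, the last term contributes $O(\tau)W'(u)$. Indeed, use Lemma~\ref{lem:spider}(c) for the seeds of $u$, and~\eqref{eq:cond} for the others. So the unsuccessful spiders account for expected weight $O_k(\gamma^2)$.

The removed pivots cost at most $k\gamma$ in expectation, and the removed seeds cost $3(k+1)\gamma^2$. The expected gain of the round is therefore at least
\[(k+1)\gamma-k\gamma-O_k(\gamma\sqrt\delta)\ge(1-\eps)\gamma.\]

\medskip
Summing over all rounds, the final independent set has expected weight at least
\[\E c(\bI)+(C-2\eps)L+(1-\eps)(1-3\eps)L-O(1)>\E c(\bI)+g.\]
This contradicts~\eqref{eq:counter}, and proves Proposition~\ref{prop:boost} and Theorem~\ref{thm:main}.\qed

\section{Conclusion}\label{sec:conclusion}

\subsection{Limitations of the method}
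Theorem~\ref{thm:main} is asymptotic, and gives nothing for the small degrees tabulated in~\cite{PS21}. It also leaves open the factor $2$ between the upper bound and random regular graphs, which we were unable to reduce.

There is a heuristic reason to expect that exchanges of this kind stop at the term $\ln\ln\Delta$. Bhatnagar, Sly and Tetali~\cite{BST16} showed that the reconstruction threshold of the hard-core model on the $\Delta$-regular tree lies at density $(\ln\Delta+(1+o(1))\ln\ln\Delta)/\Delta$, and such thresholds are believed to obstruct local search. Theorem~\ref{thm:main} reaches this density, to second order, in every triangle-free graph. We do not claim a formal barrier.

\subsection{Going further}
It would be interesting to replace the error $o(\ln\ln\Delta)$ by $O(1)$. We also do not know whether the chromatic number satisfies the same bound. The fractional setting enters through the fixed weighting $c$, which lets us discard any set of vertices of small mass.

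\end{document}
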